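\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ds}{\partial_\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Vortex filaments through collisions]{Global dynamics through collisions and invariant Gibbs measures for nearly parallel vortex filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the periodic Klein--Majda--Damodaran system for $N$ nearly parallel vortex filaments. Its Cauchy theory has so far stopped at the first collision, after which only very weak solutions were available, with no uniqueness. For any $N$ and any nonzero circulations, we prove that almost every datum with respect to the Gibbs measure generates a global solution, which passes through the collisions. This solution is the limit of the regularized dynamics, whatever the regularization of the kernel, and it is unique among random solutions with diffuse laws. The resulting flow preserves the Gibbs measures of Lions and Majda. Finally we show that collisions do take place with positive probability.
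\end{abstract}

\maketitle

\section{Introduction}

This paper is about the motion of $N\geq2$ nearly parallel vortex filaments after they have collided. In the model of R.~Klein, A.~Majda and K.~Damodaran \cite{KMD}, the $j$-th filament crosses the horizontal plane of height $\sigma$ at the point $\Psi_j(t,\sigma)\in\C$, and
\begin{equation}\label{KMD}
i\partial_t\Psi_j+\alpha_j\Gamma_j\ds^2\Psi_j+\sum_{k\neq j}\Gamma_k\frac{\Psi_j-\Psi_k}{|\Psi_j-\Psi_k|^2}=0,\qquad1\leq j\leq N.
\end{equation}
The circulations $\Gamma_j\neq0$ and the core parameters $\alpha_j>0$ are arbitrary. We take $\sigma\in\T=\R/2\pi\Z$; other periods follow by scaling. The Hamiltonian is
\[
\mathcal H=\frac12\sum_j\alpha_j\Gamma_j^2\int|\ds\Psi_j|^2+U(\Psi),\qquad U(\Psi)=-\sum_{j<k}\Gamma_j\Gamma_k\int\ln|\Psi_j-\Psi_k|.
\]
The center of vorticity $\mathcal C=\sum_j\Gamma_j\int\Psi_j$ and the angular momentum $\mathcal A=\sum_j\Gamma_j\int|\Psi_j|^2$ are also formally conserved.

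Let us first recall what happens for straight filaments, for which \eqref{KMD} is the point vortex system. Collisions are then exceptional. They are impossible if the circulations have one sign, and they concern a Lebesgue null set of data as soon as no subfamily has zero total circulation \cite{MP}. This gives a global measure-preserving flow, on which statistical mechanics can be based. For curved filaments the difference $\Psi_j-\Psi_k$ maps a two-dimensional space-time to the plane. Its zeros can therefore be stable, and one cannot expect to remove them by discarding a null set.

The known well-posedness results for \eqref{KMD} all require the filaments to stay apart. C.~Kenig, G.~Ponce and L.~Vega \cite{KPV} proved, on the line, local existence near straight filaments, and global existence near a co-rotating pair or an equilateral triangle. V.~Banica and E.~Miot \cite{BM} obtained global solutions for symmetric perturbations of regular polygons and large time existence near the square, and they gave an explicit collision. With E.~Faou they constructed self-similar collisions \cite{BFM1,BFM2}, including for circulations of one sign. R.~Jerrard and D.~Smets \cite{JS} derived the system from the Gross--Pitaevskii equation before the first collision, and left aside the continuation past it as a delicate question. In the periodic setting, P.-L.~Lions and A.~Majda \cite{LM} constructed global very weak solutions, for which no uniqueness is known (see the survey \cite{BM2}). Their main object was an equilibrium statistical theory, based on the Gibbs measures of $\mathcal H$. The invariance of these measures is suggested by Liouville's theorem, but to our knowledge no flow had been defined on their support.

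\medskip

Our aim is to construct this flow. Fix an inverse temperature $\beta>0$ and set $X=L^2(\T)^N$. Let $m$ be the distribution on $X$ of the Brownian loops
\begin{equation}\label{loops}
x_j(\sigma)=x_j^0+a_j\sum_{n\neq0}\frac{\xi_{j,n}}{|n|}e^{in\sigma},\qquad a_j=(\pi\beta\alpha_j\Gamma_j^2)^{-1/2}.
\end{equation}
Here the $\xi_{j,n}$ are independent standard complex Gaussians, and the mean $x^0\in\C^N$ is distributed according to Lebesgue measure. We set
\[
\mu=e^{-\beta U}m,\qquad\gamma=\varphi(x^0)\,m,\qquad\varphi(x^0)=\mathrm{const}\cdot e^{-|x^0|}.
\]
Thus $\mu$ is the $\sigma$-finite Gibbs measure ``$e^{-\beta\mathcal H}d\Psi$'', and $\gamma$ is a reference probability measure with the same null sets.

By a \emph{solution} we mean a continuous $X$-valued function of time such that the $|\Psi_j-\Psi_k|^{-1}$ are locally integrable in space-time and \eqref{KMD} holds in the sense of distributions. A random solution is called \emph{diffuse} if, on each compact time interval, the laws of $\Psi(t)$ have densities with respect to $\gamma$ that are bounded in $L^q(\gamma)$ for some $q>1$.

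By a \emph{regularization} we mean a smooth radial function $G:\C\to\R$, with Lipschitz gradient, such that
\[
\big|G(z)-\ln|z|\big|\leq C|z|^{-1},\qquad\big|\nabla G(z)-z/|z|^2\big|\leq C|z|^{-2}\qquad\text{for }|z|\geq1.
\]
The vortex blob $G=\frac12\ln(1+|z|^2)$ is an example. Set $G_\eps=G(\cdot/\eps)+\ln\eps$. When the kernel $z/|z|^2$ in \eqref{KMD} is replaced by $\nabla G_\eps(z)$, the nonlinearity becomes bounded and Lipschitz, so there is a global flow $\Phi^\eps_t$ on $X$. Our main result is the following.

\begin{theorem}\label{thm:flow}
Let $N\geq2$, $\Gamma_j\neq0$, $\alpha_j>0$ and $\beta>0$. For $\gamma$-almost every $x$ there is a global solution $t\mapsto\Phi_tx$ of \eqref{KMD} with initial datum $x$. It is locally H\"older continuous on $\R\times\T$, it depends measurably on $x$, and it has the following properties.

i) There is an absolute constant $c>0$ such that for every regularization $G$ and all $T,p>0$ there is $C$ with
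\[
\gamma\Big(\sup_{|t|\leq T}\|\Phi_t^\eps x-\Phi_tx\|_{L^\infty}>C\eps^c\Big)\leq C|\ln\eps|^{-p},\qquad0<\eps\leq1/2.
\]

ii) If the law of a random datum $x$ has a density in $L^q(\gamma)$ for some $q>1$, then $\Phi_tx$ is diffuse. Conversely, every diffuse random solution $\Psi$ on an interval containing $0$ satisfies almost surely $\Psi(t)=\Phi_t\Psi(0)$ for all $t$.

iii) For every $r\in\R$ and almost every $x$, we have $\Phi_{t+r}x=\Phi_t\Phi_rx$ for all $t$.
\end{theorem}

\begin{remark}
No smallness, symmetry or sign condition is needed. Moreover, let $y\in H^1(\T)^N$ be any configuration, and let $w$ be given by \eqref{loops} with standard Gaussian means. By the Cameron--Martin theorem, the law of $y+\eta w$ has a density in $L^2(\gamma)$ when $\gamma$ is taken at inverse temperature $\beta/\eta^2$. So every finite energy datum, perturbed by an arbitrarily small Brownian noise, has a unique global diffuse solution.
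\end{remark}

\begin{remark}
The uniqueness in ii) is of the kind introduced by R.~DiPerna and P.-L.~Lions \cite{DL}: it holds among families of solutions that do not concentrate on small sets. We make no claim about the continuation of an individual smooth solution. Smooth data form a null set for $\gamma$.
\end{remark}

Our second result gives a dynamical foundation to the theory of \cite{LM}.

\begin{theorem}\label{thm:gibbs}
The flow $\Phi_t$ preserves the measure $\mu$ and, almost everywhere, the quantities $\mathcal C$ and $\mathcal A$. If all the circulations are positive, then for $\theta_1>0$ and $\theta_2\in\C$ the Lions--Majda measure
\[
\mu_{LM}=\mathrm{const}\cdot\exp\big(-\theta_1\mathcal A-\mathrm{Re}(\theta_2\,\mathcal C)\big)\,\mu
\]
is an invariant probability measure. Every random solution whose law at each time is $\mu_{LM}$ is given by the flow.
\end{theorem}

Finally, the flow really does cross the singular set, even for circulations of one sign.

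\begin{theorem}\label{thm:coll}
Let $j\neq k$ and let $J$ be a time interval of positive length. For a set of data of positive measure, the filaments $j$ and $k$ of $\Phi_tx$ collide at uncountably many times of $J$.
\end{theorem}

Let us explain the difficulty. In J.~Bourgain's invariant measure argument \cite{Bo94}, invariance serves to iterate a local theory. Here the local theory is what is missing. The linearized system contains a potential of size $|\Psi_j-\Psi_k|^{-2}$, which just fails to be integrable. The vector field does not take values in the Cameron--Martin space, so the theory of flows on Wiener space \cite{AF} does not apply either. Our key observation is that the roughness of the filaments averages this potential. We show that its part at scale $1/\lambda$, which has size $\lambda^2$, acts on Schr\"odinger waves with norm $O(\lambda^{-c})$. This holds along any approximate solution with diffuse laws.

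The phenomenon is akin to regularization by noise \cite{Da,CG}, although the equation is deterministic and only the datum is random. We compare the solution with a Gaussian free wave on short time intervals, in the spirit of \cite{DR}. For the free wave we combine an inequality of G.~Pisier with the noncommutative Khintchine inequality. Bounds of the latter type appear in the random tensor theory of Y.~Deng, A.~Nahmod and H.~Yue \cite{DNY} and, for random potentials, in \cite{BDH}.

\medskip

Section \ref{sec:flow} contains the proof of Theorem \ref{thm:flow}. Theorems \ref{thm:gibbs} and \ref{thm:coll} are deduced in Sections \ref{sec:gibbs} and \ref{sec:coll}. Constants may depend on the parameters of the system, on $\beta$ and $G$, on the numbers $T$ and $K$ below, and on auxiliary exponents such as $p$ and $\eta$. They never depend on $\eps$, on the scales $\lambda$ and $\Lambda$, or on the particular process considered.

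\section{Proof of Theorem \ref{thm:flow}}\label{sec:flow}

\subsection{Notation and useful quantities}
We write $x_{jk}=x_j-x_k$, $F(z)=z/|z|^2$, $\kappa_j=\alpha_j\Gamma_j$ and $\mathcal K=\{\pm\kappa_j\}$. We set
\[
\mathcal L\Psi=(i\partial_t\Psi_j+\kappa_j\ds^2\Psi_j)_j,\qquad S(t)x=(e^{it\kappa_j\ds^2}x_j)_j,\qquad D_a(x)=\sum_{j<k}\int_\T|x_{jk}|^{-a},
\]
and $D=D_{3/2}$. The projector on the frequencies $|n|\leq M$ is $P_M$. The potential energy with $G_\eps$ in place of the logarithm is $U_\eps$. For $\eps\leq1$ we have $|G_\eps(z)|\leq C(1+|\ln|z||)$, so by Jensen's inequality
\begin{equation}\label{Ubound}
|U(x)|+|U_\eps(x)|\leq C\big(1+D(x)+\ln(1+\|x\|_{L^2})\big).
\end{equation}

For a function $g$ on $\C$, set $g_\lambda=\lambda^2g(\lambda\,\cdot)$. Fix a radial Schwartz function $\rho$ with $\hat\rho=1$ on $\{|\zeta|\leq1\}$ and $\hat\rho=0$ on $\{|\zeta|\geq2\}$. By Newton's theorem, $\rho*\ln|\cdot|$ is a regularization. For $\eps=1/\lambda$ its kernel is $F^\lambda=F*\rho_\lambda$. We denote its flow by $\Theta^\lambda_t$, and we set $\mathcal N^\lambda(x)_j=\sum_{k\neq j}\Gamma_kF^\lambda(x_{jk})$. For any regularization and $1\leq\lambda\leq1/\eps$,
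\begin{equation}\label{kernel}
|\nabla G_\eps(z)-F(z)|+|F^\lambda(z)-F(z)|\leq\frac C{|z|(1+\lambda|z|)},\qquad|\nabla^rF^\lambda|\leq C_r\lambda^{r+1}.
\end{equation}

Let $\mathcal G$ be the set of functions $g:\C\to\C$ such that $|g(z)|\leq\la z\ra^{-4}$ and $\hat g$ is supported in $\{1/2\leq|\zeta|\leq2\}$. We also fix a function $\nu$ comparable to $\la z\ra^{-4}$ whose Fourier transform is supported in the unit disc. (Convolve $\la z\ra^{-4}$ with the squared modulus of a suitable band-limited Schwartz function.) Since $g=g*\rho_2$ for $g\in\mathcal G$, we have
\begin{equation}\label{weights}
|\nabla^rg_\lambda(z+z')|\leq C_r\lambda^r\la\lambda z'\ra^4\nu_\lambda(z),\quad\nu_\lambda(z+z')\leq C\la\lambda z'\ra^4\nu_\lambda(z),\quad\nu_\lambda\leq C\nu_{\lambda/2}.
\end{equation}
For $\lambda$ a power of $2$, each of the functions $\partial_zF^\lambda$, $\partial_{\bar z}F^\lambda$ and $\nu_\lambda$ can be written as
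\begin{equation}\label{LP}
g^1+C\sum_{\ell=2,4,\dots,\lambda}(g^\ell)_\ell,\qquad\|g^1\|_{W^{1,\infty}}\leq C,\quad g^\ell\in\mathcal G.
\end{equation}
Indeed $\rho_\lambda=\rho+\sum_\ell(\rho-\rho_{1/2})_\ell$ and $\nu_\lambda=\nu_\lambda*\rho_\lambda$. So $Cg^\ell$ is the convolution of $\rho-\rho_{1/2}$ with $\partial_zF$, $\partial_{\bar z}F$ or $\nu_{\lambda/\ell}$. In the first two cases the pieces do not depend on $\lambda$.

An event holds \emph{with overwhelming probability} if its complement has probability at most $C_p\lambda^{-p}$ for every $p$. We write $A\prec B$ if for every $\eta>0$ the inequality $A\leq\lambda^\eta B$ holds with overwhelming probability.

\subsection{Preliminary lemmas}
We use three known inequalities. The first is van der Corput's estimate \cite[Theorem 2.2]{GK}: for $\kappa\in\mathcal K$ and an interval of integers $J$,
\begin{equation}\label{vdC}
\Big|\sum_{n\in J}e^{i(n\sigma-\kappa n^2t)}\Big|\leq C\big(|J||t|^{1/2}+|t|^{-1/2}\big).
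\end{equation}
The second is Pisier's inequality \cite[Theorem 2.2]{Pi}. If $f$ is a smooth Lipschitz map from $\R^d$ to a finite-dimensional normed space, $\xi$ and $\xi'$ are independent standard Gaussian vectors, and $p\geq1$, then
\begin{equation}\label{Pisier}
\|f(\xi)-\E f(\xi)\|_{L^p}\leq\tfrac\pi2\|\nabla f(\xi)\cdot\xi'\|_{L^p}.
\end{equation}
For the third, let $E,E'$ be Hilbert spaces of dimension at most $d$, and let $\mathcal I$ have at most $d$ elements. Let $A_\bn$, $\bn\in\mathcal I^r$, be sesquilinear forms on $E\times E'$. For $\mathcal S\subset\{1,\dots,r\}$, the \emph{flattening} $A^{\mathcal S}$ is the form $\sum_\bn A_\bn(u_{\bn_{\mathcal S}},v_{\bn_{\mathcal S^c}})$ on $\ell^2(\mathcal I^{\mathcal S};E)\times\ell^2(\mathcal I^{\mathcal S^c};E')$. For independent standard complex Gaussians $\xi^i_n$, and for the operator norm on forms,
\begin{equation}\label{NCK}
\Big\|\sum_\bn\xi^1_{n_1}\cdots\xi^r_{n_r}A_\bn\Big\|_{L^p}\leq C_{r,p,\eta}\,d^\eta\max_{\mathcal S}\|A^{\mathcal S}\|\qquad\text{for all }\eta>0.
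\end{equation}
This is the noncommutative Khintchine inequality \cite{LP}, applied $r$ times in a Schatten class of large exponent; see \cite{HP,BLNH}.

\begin{lemma}\label{lem:occ}
For $0<a<2$ and $\theta>0$ we have $e^{\theta D_a}\in L^1(\gamma)$. The functions $e^{\theta|U|}$ and $e^{\theta|U_\eps|}$, $\eps\leq1$, are bounded in $L^1(\gamma)$.
\end{lemma}

\begin{proof}
A planar Brownian motion $B$ with any starting point satisfies $\E\int_0^r|B|^{-a}\leq Cr^{1-a/2}$. Expanding the exponential and using the Markov property (Khasminskii's lemma), we get $\E\exp(\theta\int_0^r|B|^{-a})\leq2$ for small $r$. Iterating, we get a bound for every $r$, uniform in the starting point.

The process $\mathfrak b(\sigma)=x_{jk}(\sigma)-x_{jk}(0)$ is a multiple of a Brownian bridge. On each half of $[0,2\pi]$, reversing time on the second, its law has a bounded density with respect to that of a Brownian motion. Hence $\sup_y\E\exp(\theta\int|y+\mathfrak b|^{-a})<\infty$ for all $\theta$. Given the nonzero modes, $x_{jk}(0)$ has a density at most $Ce^{|\xi|/2}e^{-|y|/2}$, where $\xi=x_{jk}(0)-x_{jk}^0$ is Gaussian. H\"older's inequality gives the first claim. The second then follows from \eqref{Ubound}.
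\end{proof}

\begin{lemma}\label{lem:reg}
The flow $\Phi^\eps_t$ preserves $\mathcal C$, $\mathcal A$ and the measure $e^{-\beta U_\eps}m$. For $\eps\leq1$, $|t|\leq T$ and every Borel set $A\subset X$,
\begin{equation}\label{dom}
\gamma(\Phi^\eps_tx\in A)\leq C\gamma(A)^{1/8}.
\end{equation}
\end{lemma}

\begin{proof}
The quantities $\mathcal C$ and $\mathcal A$ are conserved because $\nabla G_\eps(z)$ is odd and is a real multiple of $z$. Consider the truncated system with potential energy $U_\eps(P_Mx)$. By Liouville's theorem for the low modes and rotation invariance for the high ones, its flow preserves $e^{-\beta U_\eps(P_Mx)}m$. This flow converges to $\Phi^\eps_t$ in $X$ as $M\to\infty$, by Gronwall's lemma, and it changes $\|x\|_{L^2}$ by at most $C(\eps)|t|$. On bounded sets $m$ is finite and $U_\eps$ is Lipschitz. Testing against bounded continuous functions with bounded support, we obtain the invariance.

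For \eqref{dom} we use an argument of A.~B.~Cruzeiro \cite{Cr}. The image of $\gamma_\eps=e^{-\beta U_\eps}\gamma$ by $\Phi_t^\eps$ is $k_t\gamma_\eps$, where $k_t(x)=\varphi((\Phi^\eps_{-t}x)^0)/\varphi(x^0)$. The mean moves with a speed that is bounded for fixed $\eps$, and is at most $C(1+D)$ uniformly in $\eps$. So $\mathsf k=\sup_{|t|\leq T}\int k_t^2\,d\gamma_\eps$ is finite, and by Jensen's inequality
\[
\int k_t^2\,d\gamma_\eps\leq\frac1t\int_0^t\!\!\int e^{2CT(1+D(\Phi^\eps_{-r}x))}d\gamma_\eps\,dr\leq\big\|e^{2CT(1+D)}\big\|_{L^2(\gamma_\eps)}\,\mathsf k^{1/2}.
\]
By Lemma \ref{lem:occ}, $\mathsf k\leq C$. The same lemma gives $\gamma(A)\leq C\gamma_\eps(A)^{1/2}$ and $\gamma_\eps(A)\leq C\gamma(A)^{1/2}$. Therefore
\[
\gamma(\Phi^\eps_tx\in A)\leq C\gamma_\eps(\Phi^\eps_tx\in A)^{1/2}\leq C\gamma_\eps(A)^{1/4}\leq C\gamma(A)^{1/8}.\qedhere
\]
\end{proof}

\subsection{The approach}
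Fix $T>0$ and $K>1$. For $\Lambda\geq1$, a random element $\Psi$ of $C([0,T];X)$ is called \emph{$\Lambda$-admissible} if
\begin{align}
&\PP(\Psi(t)\in A)\leq K\gamma(A)^{1/K}\quad\text{for all }t\in[0,T]\text{ and all Borel sets }A,\label{A1}\\
&\mathcal L\Psi+\mathcal N^\Lambda(\Psi)=R,\qquad|R|\leq K\sum_{j<k}\frac1{|\Psi_{jk}|(1+\Lambda|\Psi_{jk}|)}.\label{A2}
\end{align}
Condition \eqref{A1} transfers overwhelming probability from $\gamma$ to $\Psi(t)$, and it gives $\|f(\Psi(t))\|_{L^p}\leq C\|f\|_{L^{2Kp}(\gamma)}$. It holds for some $K$ if and only if the densities of $\Psi(t)$ are bounded in some $L^q(\gamma)$, $q>1$. One direction is H\"older's inequality; for the other, take for $A$ a superlevel set of the density.

By \eqref{kernel} and \eqref{dom}, the following statements hold, up to a change of $K$ that does not depend on the scales.
\begin{itemize}
\item A $\Lambda$-admissible process is $\lambda$-admissible for $1\leq\lambda\leq\Lambda$.
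\item A diffuse solution is $\Lambda$-admissible for every $\Lambda$.
\item If $x$ has law $\gamma$, then $\Phi^\eps_tx$ is $\Lambda$-admissible for $\Lambda\leq1/\eps$.
\item A $\Lambda$-admissible process remains so if, after a deterministic time, it is continued by the flow $\Theta^\Lambda$.
\end{itemize}
Theorem \ref{thm:flow} will follow from one comparison result.

\begin{proposition}\label{prop:comp}
There is an absolute constant $c>0$ such that, for dyadic $\Lambda\geq2$, every $\Lambda$-admissible process $\Psi$ and every $p$,
\[
\PP\Big(\sup_{0\leq t\leq T}\|\Psi(t)-\Theta^\Lambda_t\Psi(0)\|_{L^\infty}>\Lambda^{-c}\Big)\leq C_p(\ln\Lambda)^{-p}.
\]
\end{proposition}

To prove it we estimate the potentials $g_\lambda(\Psi_{jk})$, first for free waves (\S\ref{ss:free}) and then for admissible processes (\S\ref{ss:nonlin}). This controls the linearized flow (\S\ref{ss:lin}). We then join $\Psi$ to $\Theta^\Lambda_t\Psi(0)$ by a chain of admissible processes, so close to each other that the linearization suffices (\S\ref{ss:chain}). We begin with the regularity of the paths.

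\begin{lemma}\label{lem:holder}
Let $\Psi$ be admissible, or let $\Psi(t)=S(t)x$ with $x$ of law $\gamma$. For $\eta>0$, $\alpha<1/2$ and $M\geq1$, the random variables
\[
M^{1/2-\eta}\|(1-P_M)\Psi\|_{L^\infty([0,T]\times\T)},\qquad\sup_t\|\Psi(t)\|_{C^\alpha(\T)},\qquad\|\Psi\|_{C^{1/8}([0,T]\times\T)}
\]
have moments of all orders, bounded independently of $M$.
\end{lemma}

\begin{proof}
Let $\Psi_M=(P_{2M}-P_M)\Psi$. By \eqref{loops} and \eqref{A1}, $\|\ds^r\Psi_M(t,\sigma)\|_{L^p}\leq CM^{r-1/2}$ for $r=0,1,2$. By \eqref{A2}, $|\partial_t\Psi_M|\leq C|\ds^2\Psi_M|+CM(1+D(\Psi))$, so $\|\partial_t\Psi_M(t,\sigma)\|_{L^p}\leq CM^{3/2}$. We interpolate between $L^p$ and $W^{1,p}$ of $[0,T]\times\T$, with $p$ large, and use the Sobolev embedding. For $0\leq\vartheta\leq1/8$, the moments of $\|\Psi_M\|_{C^\vartheta([0,T]\times\T)}$ are then at most $CM^{-1/2+2\vartheta+\eta}$. The modes $|n|\leq1$ are treated in the same way. It remains to sum over dyadic blocks, using Bernstein's inequality for the $C^\alpha(\T)$ norm.
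\end{proof}

\subsection{The potential along a free wave}\label{ss:free}
We fix the parameters
\[
\delta=10^{-5},\qquad M_\pm=\lambda^{2\pm2\delta},\qquad\tau=T/\lceil T\lambda^{19/10}\rceil\sim\lambda^{-19/10}.
\]
A \emph{$\kappa$-wave} is a function $u=e^{it\kappa\ds^2}f$ with $f\in L^2(\T)$. For $x$ of law $\gamma$ and $j\neq k$, define on $Q=[0,\tau]\times\T$
\[
Z=(S(t)P_{M_+}x)_{jk},\qquad Y=(S(t)P_{M_-}x)_{jk},\qquad\|u\|_*^2=\iint_Q(1+\nu_\lambda(Y))|u|^2.
\]

\begin{proposition}\label{prop:free}
Let $g\in\mathcal G$, $\omega\in\R$, $\kappa,\kappa'\in\mathcal K$, and let $\mathcal R\subset\Z$ have at most $C\lambda^{100}$ elements. With overwhelming probability, uniformly in these choices,
\[
\Big|\iint_Qe^{i\omega t}g_\lambda(Z)\,u\bar v\Big|\leq\lambda^{-1/50}\|u\|_*\|v\|_*
\]
for all $\kappa$-waves $u$ and $\kappa'$-waves $v$ with frequencies in $\mathcal R$.
\end{proposition}

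\begin{proof}
We may assume that $\lambda$ is large. We condition on the modes $|n|\leq M_-$, so that $Y$ and the norm $\|\cdot\|_*$ are deterministic. All bounds will be uniform in $Y$. Forms are measured in the operator norm associated with $\|\cdot\|_*$.

Let $\mathcal I=\{n:M_-<|n|\leq M_+\}$, and let $p_n$ be the probability on $\mathcal I$ proportional to $n^{-2}$. For $\tilde\kappa\in\mathcal K$ put $e^{\tilde\kappa}_n=\sqrt{p_n}\,e^{i(n\sigma-\tilde\kappa n^2t)}$. Note that $\overline{e^{\tilde\kappa}_n}=e^{-\tilde\kappa}_{-n}$.

\smallskip
\emph{Step 1: products of waves.} Let $0\leq r\leq400$ and $\tilde\kappa_1,\dots,\tilde\kappa_r\in\mathcal K$. Given $\kappa$-waves $u_\bn=e^{it\kappa\ds^2}f_\bn$, $\bn\in\mathcal I^r$, set $\mathbf u=\sum_\bn u_\bn e^{\tilde\kappa_1}_{n_1}\cdots e^{\tilde\kappa_r}_{n_r}$. We claim that
\begin{equation}\label{prod}
\iint_Q\nu_\lambda(Y)|\mathbf u|^2\leq\sum_\bn\|u_\bn\|_*^2\times\begin{cases}1&\text{for all }r,\\C\lambda^{-1/20}&\text{for }r\geq200.\end{cases}
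\end{equation}
The first bound is the Cauchy--Schwarz inequality, since $\sum_n|e_n^{\tilde\kappa}|^2=1$. For the second, let
\[
\Pi(t,\sigma)=\prod_{l=1}^r\sum_{n\in\mathcal I}p_ne^{i(n\sigma-\tilde\kappa_ln^2t)},\qquad t_*=\lambda^{-4+1/20}.
\]
By \eqref{vdC} and summation by parts on dyadic blocks, each factor is bounded by $C(|t|^{1/2}+M_-^{-1}|t|^{-1/2})$. For $t_*\leq|t|\leq\tau$ this is at most $\lambda^{-1/50}$, and so $|\Pi|\leq\lambda^{-4}$. The spatial frequencies of $\Pi$ are at most $rM_+$. Hence its Fourier coefficients satisfy
\[
\sum_n|\hat\Pi(t,n)|\leq\begin{cases}1&\text{for all }t,\\CM_+^{1/2}\lambda^{-4}&\text{for }t_*\leq|t|\leq\tau.\end{cases}
\]
Let $\mathcal T$ be the operator $(f_\bn)\mapsto\mathbf u$ from $\ell^2(L^2(\T))$ to $L^2(Q)$. Then $\mathcal T\mathcal T^*$ is a convolution in time. Its kernel at time $t$ is the Fourier multiplier $n'\mapsto\sum_n\hat\Pi(t,n)e^{-i\kappa(n'-n)^2t}$. By Schur's test,
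\[
\|\mathcal T\|^2\leq2t_*+C\tau M_+^{1/2}\lambda^{-4}\leq Ct_*.
\]
Since $\nu_\lambda\leq C\lambda^2$, $\tau\|f_\bn\|_{L^2}^2\leq\|u_\bn\|_*^2$ and $\lambda^2t_*/\tau\sim\lambda^{-1/20}$, the claim follows.

\smallskip
\emph{Step 2: a decoupled chaos.} Let $W$ be a deterministic function with $|W|\leq\nu_\lambda(Y)$. For $1\leq l\leq400$ let $\Xi_l=\sum_{n\in\mathcal I}\xi^l_ne_n^{\tilde\kappa_l}$, with independent Gaussians. Consider the random form
\begin{equation}\label{chaos}
(u,v)\mapsto\iint_QW\,\Xi_1\cdots\Xi_{400}\,u\bar v
\end{equation}
on waves with frequencies in $\mathcal R$. Each flattening is of the type $\iint_QW\mathbf u\bar{\mathbf v}$, with $\mathbf u$ and $\mathbf v$ as in Step 1, and one of the two has at least $200$ factors. By \eqref{prod}, all the flattenings have norm at most $C\lambda^{-1/40}$. By \eqref{NCK}, the moments of the norm of \eqref{chaos} are at most $C\lambda^{-1/40+\eta}$.

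\smallskip
\emph{Step 3: reduction to the chaos.} The field $Z'=Z-Y$ is a sum of two independent fields of the type $\Xi_l$, with coefficients of size $M_-^{-1/2}=\lambda^{-1+\delta}$. By Lemma \ref{lem:holder}, the moments of $\|Z'\|_{L^\infty}$ are at most $C\lambda^{-1+\delta+\eta}$. Let $Z^1,\dots,Z^{400}$ be independent copies of $Z'$, and set
\[
\mathcal Q_r(u,v)=\iint_Qe^{i\omega t}\,\nabla^rg_\lambda(Y+Z')[Z^1,\dots,Z^r]\,u\bar v.
\]
We have to estimate $\mathcal Q_0$. Let $\E'$ be the expectation in $Z'$ alone. By \eqref{Pisier},
\[
\|\mathcal Q_r\|_{L^p}\leq\|\E'\mathcal Q_r\|_{L^p}+\tfrac\pi2\|\mathcal Q_{r+1}\|_{L^p},\qquad0\leq r<400.
\]
At each point, $Z'$ is a rotation invariant Gaussian with variance comparable to $\lambda^{-2+2\delta}$. The Fourier transform of $g_\lambda$ is bounded and supported in $\{\lambda/2\leq|\zeta|\leq2\lambda\}$. Fourier inversion gives
\[
|\E'\nabla^rg_\lambda(Y+Z')|\leq C\lambda^{2+r}\exp(-\lambda^{2\delta}/C).
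\]
The norm of such a form is at most the supremum of its potential, so $\|\E'\mathcal Q_r\|_{L^p}\leq C\lambda^{-1}$.

Finally we condition on $Z'$ and expand $\mathcal Q_{400}$ in the two components of each $Z^l$ and their conjugates. By \eqref{weights} we obtain $4^{400}$ forms of type \eqref{chaos}, with coefficients bounded by $C\lambda^{400\delta}\la\lambda\|Z'\|_{L^\infty}\ra^4$. Thus
\[
\|\mathcal Q_0\|_{L^p}\leq C_{p,\eta}\,\lambda^{404\delta-1/40+\eta}.
\]
Since $404\delta-1/40<-1/50$, Markov's inequality concludes the proof.
\end{proof}

\subsection{The potential along an admissible process}\label{ss:nonlin}
For a bounded function $V$ on $[0,T]\times\T$ and $\omega\in\R$, set
\[
[V]_\omega=\max_{\kappa,\kappa'\in\mathcal K}\ \sup_{\|f\|_{L^2}=\|f'\|_{L^2}=1}\Big|\int_0^T\!\!\int_\T e^{i\omega t}\,V\,e^{it\kappa\ds^2}f\;\overline{e^{it\kappa'\ds^2}f'}\,\Big|.
\]
Clearly $[V]_\omega\leq T\|V\|_{L^\infty}$. If $|V|\leq W$, then $[V]_\omega\leq[W]_0$ by the Cauchy--Schwarz inequality.

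\begin{proposition}\label{prop:key}
Let $\lambda$ be dyadic, let $\Psi$ be $\lambda$-admissible and let $j\neq k$. For all $p<\infty$, uniformly in $g\in\mathcal G$ and $\omega\in\R$,
\[
\big\|[g_\lambda(\Psi_{jk})]_\omega\big\|_{L^p}\leq C_p\lambda^{-\delta/2},\qquad\big\|[\nu_\lambda(\Psi_{jk})]_0\big\|_{L^p}\leq C_p.
\]
\end{proposition}

\begin{proof}
Write $V=g_\lambda(\Psi_{jk})$ and $B_\lambda=[\nu_\lambda(\Psi_{jk})]_0$.

\smallskip
\emph{Step 1: reduction to finitely many frequencies.} Fix $\kappa,\kappa'$. Extend $V$ by zero to $\R\times\T$, and let $\tilde V(\Omega,l)=\frac1{2\pi}\iint Ve^{i(\Omega t+l\sigma)}$. In the Fourier basis, the form defining $[V]_\omega$ has entries
\[
\tilde V(\Omega_{n,n'},n-n'),\qquad\Omega_{n,n'}=\omega-\kappa n^2+\kappa'n'^2.
\]
Call $(n,n')$ \emph{degenerate} if $\kappa=\kappa'$ and $n=n'$. The degenerate entries are all equal. For the other pairs, and for fixed $n-n'$, the number $\Omega_{n,n'}$ is a polynomial in $n$ of degree one or two whose leading coefficient is bounded away from zero. So it falls in a given unit interval for at most $C$ values of $n$.

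Let $\mathcal R$ consist of $0$ and of the $n,n'$ that occur in a nondegenerate pair with $|\Omega_{n,n'}|+|n-n'|\leq\lambda^{50}$. This set is deterministic and has at most $C\lambda^{100}$ elements. If $\phi$ is supported in $[0,T]$, then $\hat\phi$ is its own convolution with a fixed Schwartz function, whence
\[
\sum_{l\in\Z}\la l\ra^{2\vartheta}\sup_{[l,l+1]}|\hat\phi|^2\leq C\|\phi\|^2_{H^\vartheta(\R)},\qquad\vartheta=0,\ 1/10.
\]
Therefore the nondegenerate entries outside $\mathcal R\times\mathcal R$ form a matrix of Hilbert--Schmidt norm at most
\[
C\lambda^{-5}\|V\|_{H^{1/10}(\R\times\T)}\leq C\lambda^{-5}\|V\|_{C^{1/8}([0,T]\times\T)}\prec\lambda^{-2},
\]
by Lemma \ref{lem:holder}. What remains is the block $\mathcal R\times\mathcal R$, together with a multiple of the identity on the complement if $\kappa=\kappa'$. This multiple is an entry of the block. Up to an error $\prec\lambda^{-2}$, it thus suffices to consider waves with frequencies in $\mathcal R$.

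\smallskip
\emph{Step 2: comparison with free waves.} Divide $[0,T]$ into intervals $I=[t_I,t_I+\tau]$. On $I\times\T$ set
\[
Z_I=(S(t-t_I)P_{M_+}\Psi(t_I))_{jk},\qquad Y_I=(S(t-t_I)P_{M_-}\Psi(t_I))_{jk}.
\]
We claim that
\begin{equation}\label{freeze}
\max_I\|\Psi_{jk}-Z_I\|_{L^\infty}\prec\lambda^{-1-\delta},\qquad\max_I\|\Psi_{jk}-Y_I\|_{L^\infty}\prec\lambda^{-1+\delta}.
\end{equation}
We use \eqref{A2} at the scale $\ell=\lambda^{2/5}$, with a remainder satisfying $\|R\|_{L^1(\T)}\leq C\ell^{-1/2}D(\Psi)$. Duhamel's formula reads
\[
\Psi(t)-S(t-t_I)P_{M_+}\Psi(t_I)=(1-P_{M_+})\Psi(t)+i\int_{t_I}^tS(t-r)P_{M_+}\big(\mathcal N^\ell(\Psi)-R\big)(r)\,dr.
\]
The first term is $\prec\lambda^{-1-\delta}$ by Lemma \ref{lem:holder}. Next, for small $\eta>0$,
\[
\|S(t-r)P_{M_+}\mathcal N^\ell(\Psi)\|_{L^\infty}\leq CM_+^\eta\|\mathcal N^\ell(\Psi)\|_{H^{1/2-\eta}}\leq CM_+^\eta\ell^2\big(1+\|\Psi\|_{C^{(1-\eta)/2}}\big).
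\]
So the contribution of $\mathcal N^\ell$ is $\prec\tau\ell^2\sim\lambda^{-11/10}$. By \eqref{vdC}, that of $R$ is at most
\[
C\ell^{-1/2}\int_{t_I}^t\big(M_+|t-r|^{1/2}+|t-r|^{-1/2}\big)D(\Psi(r))\,dr.
\]
For every finite $q$, the norm $\|D(\Psi)\|_{L^q(0,T)}$ has moments of all orders, by Lemma \ref{lem:occ} and \eqref{A1}. By H\"older's inequality with $q$ large, the last integral term is
\[
\prec\ell^{-1/2}(M_+\tau^{3/2}+\tau^{1/2})\leq C\lambda^{-21/20+2\delta}.
\]
This proves the first bound in \eqref{freeze}. The second follows, because $\max_I\|Z_I-Y_I\|_{L^\infty}\prec\lambda^{-1+\delta}$ by Lemma \ref{lem:holder} for free waves, \eqref{A1} and a union bound.

\smallskip
\emph{Step 3: summation.} By \eqref{weights} and \eqref{freeze}, uniformly on all the sets $I\times\T$,
\[
|V-g_\lambda(Z_I)|\prec\lambda^{-\delta}\nu_\lambda(\Psi_{jk}),\qquad\nu_\lambda(Y_I)\prec\lambda^{4\delta}\nu_\lambda(\Psi_{jk}).
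\]
By \eqref{A1}, the conclusion of Proposition \ref{prop:free} holds with overwhelming probability for all the data $\Psi(t_I)$ simultaneously. We sum it over $I$ by the Cauchy--Schwarz inequality. For a normalized wave $u$ we have $\sum_I\iint_{I\times\T}(1+\nu_\lambda(Y_I))|u|^2\prec1+\lambda^{4\delta}B_\lambda$. Hence
\[
[V]_\omega\prec\lambda^{-2}+\lambda^{-\delta}B_\lambda+\lambda^{-1/50}(1+\lambda^{4\delta}B_\lambda).
\]
So $[V]_\omega\leq\lambda^{-\delta/2}(1+B_\lambda)$ with overwhelming probability. On the exceptional event we use $[V]_\omega\leq T\lambda^2$. With $b_\lambda=\|B_\lambda\|_{L^p}$, this gives
\begin{equation}\label{rec}
\big\|[g_\lambda(\Psi_{jk})]_\omega\big\|_{L^p}\leq C_p\lambda^{-\delta/2}(1+b_\lambda).
\end{equation}

\smallskip
\emph{Step 4: induction on the scale.} We decompose $\nu_\lambda$ by \eqref{LP} and apply \eqref{rec} at each scale $\ell\leq\lambda$. Since $b_\ell\leq Cb_{\ell/2}$ by \eqref{weights}, we find
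\[
b_\lambda\leq C_p+C_p\sum_{\ell=2,4,\dots,\lambda}\ell^{-\delta/2}\,b_{\ell/2},
\]
and the same inequality holds at all smaller dyadic scales. The series $\sum\ell^{-\delta/2}$ converges, so the discrete Gronwall lemma gives $b_\lambda\leq C_p$. We conclude by \eqref{rec}.
\end{proof}

\subsection{The linearized system}\label{ss:lin}
We now pass to the spaces of \cite{Bo93}. Let $H^b_tH^s_\sigma$ be the mixed Sobolev space on $(\R/2T\Z)\times\T$. Set
\[
\theta=\delta/10,\qquad s=\theta/4,\qquad b_0=\tfrac12+\tfrac\theta4,\qquad b=(1-\theta)b_0<\tfrac12.
\]
Let $\|V\|_\M$ be the maximum over $\kappa,\kappa'\in\mathcal K$ of the norm of
\[
\mathcal V=\mathbf 1_{[0,T]}(t)\,e^{-it\kappa'\ds^2}\,V\,e^{it\kappa\ds^2}\ :\ H^b_tH^{-s}_\sigma\to H^{-b}_tH^{-s}_\sigma.
\]
Multiplication by a $C^\alpha$ function is bounded on $H^{-r}(\T)$ for $0\leq r<\alpha<1$. In particular
\begin{equation}\label{trivial}
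\|V\|_\M\leq C\sup_t\|V(t)\|_{C^{1/6}}.
\end{equation}

\begin{corollary}\label{cor:M}
If $\Psi$ is $\Lambda$-admissible and $\lambda\leq\Lambda$ are dyadic, then for all $p<\infty$
\[
\E\|\nabla F^\lambda(\Psi_{jk})\|_\M^p+\E\|\nu_\lambda(\Psi_{jk})\|_\M^p\leq C_p,\qquad\E\|(\nabla F^\Lambda-\nabla F^\lambda)(\Psi_{jk})\|_\M^p\leq C_p\lambda^{-\theta p}.
\]
\end{corollary}

\begin{proof}
Let $V=g_\lambda(\Psi_{jk})$ with $g\in\mathcal G$. Expanding in Fourier series in time, we bound the squared norm of $\mathcal V:H^{b_0}_tL^2_\sigma\to H^{-b_0}_tL^2_\sigma$ by
\[
C\sum_{l,l'\in\Z}\la l\ra^{-2b_0}\la l'\ra^{-2b_0}[V]^2_{\pi(l-l')/T}.
\]
Since $b_0>1/2$, Minkowski's inequality and Proposition \ref{prop:key} show that this norm has moments $O(\lambda^{-\delta/2})$. On the other hand, the norm of $\mathcal V$ on $L^2_tH^{-1/4}_\sigma$ is at most $C\sup_t\|V(t)\|_{C^{1/3}}$, which has moments $O(\lambda^3)$. By interpolation, the moments of $\|V\|_\M$ are $O(\lambda^{-(1-\theta)\delta/2+3\theta})=O(\lambda^{-\theta})$. We conclude by summing in \eqref{LP}, using \eqref{trivial} for the first piece.
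\end{proof}

\begin{lemma}\label{lem:lin}
Let $V_{jl},V'_{jl}\in L^\infty(0,T;C^{1/3}(\T))$ have $\M$-norms at most $L$, with $L\geq1$. Let $h\in C([0,T];H^{-s})$ solve
\[
(\mathcal Lh)_j+\sum_l(V_{jl}h_l+V'_{jl}\bar h_l)=E_j,\qquad h(0)=0.
\]
Then $\|h(t)\|_{H^{-s}}\leq\exp(CL^q)\int_0^t\|E\|_{H^{-s}}$, where $q$ is an absolute constant.
\end{lemma}

\begin{proof}
The potentials are bounded multipliers on $H^{-s}$. So the homogeneous system has a propagator on $H^{-s}$, and it suffices to bound its norm by $\exp(CL^q)$.

Fix $b'\in(b,1/2)$. For an interval $J\subset[0,T]$ and a function $f$ with values in a Hilbert space, $\|\mathbf 1_Jf\|_{H^{b'}}$ and $|J|^{-1/2}\|\mathbf 1_Jf\|_{L^2}$ are both bounded by $C\|f\|_{H^{1-b}(0,T)}$, because $b'<1/2<1-b$. By interpolation, for some $q$,
\[
\|\mathbf 1_Jf\|_{H^b}\leq C|J|^{1/q}\|f\|_{H^{1-b}(0,T)}.
\]
Let $h$ solve the homogeneous system on $J=[r,r']$. Put $f=S(-t)h$ on $J$, and extend $f$ by constants on both sides. Then $f$ is Lipschitz in time. Its derivative is a sum of operators of type $\mathcal V$ applied to the components of $\mathbf 1_Jf$ and $\mathbf 1_J\bar f$. Therefore
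\[
\|f\|_{H^{1-b}(0,T;H^{-s})}\leq C\|h(r)\|_{H^{-s}}+CL|J|^{1/q}\|f\|_{H^{1-b}(0,T;H^{-s})}.
\]
If $|J|\leq(2CL)^{-q}$ we absorb the last term and obtain $\sup_J\|h\|_{H^{-s}}\leq C\|h(r)\|_{H^{-s}}$. It remains to iterate $O(L^q)$ times.
\end{proof}

\subsection{Proof of Proposition \ref{prop:comp}}\label{ss:chain}
We may assume that $\Lambda$ is large. We use a telescoping argument familiar from numerical analysis. Let $\Delta=T\Lambda^{-30}$ and $t_n=n\Delta$ for $0\leq n\leq\Lambda^{30}$, and define
\[
\Psi^{(n)}(t)=\Psi(t)\ \text{ for }t\leq t_n,\qquad\Psi^{(n)}(t)=\Theta^\Lambda_{t-t_n}\Psi(t_n)\ \text{ for }t\geq t_n.
\]
All these processes are $\Lambda$-admissible with a common constant. The first is $\Theta_t^\Lambda\Psi(0)$ and the last is $\Psi$.

Let $\lambda$ be the largest power of $2$ not exceeding $\Lambda^{s/200}$, and let $L=(\ln\Lambda)^{1/(2q)}$. Consider the event on which, for all $j\neq k$ and all $n$,
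\begin{align}
&\|\nabla F^\lambda(\Psi^{(0)}_{jk})\|_\M\leq L,\label{E1}\\
&\|(\nabla F^\Lambda-\nabla F^\lambda)(\Psi^{(n)}_{jk})\|_\M\leq1,\qquad\sup_t\|\Psi^{(n)}(t)\|_{C^{1/3}}\leq\Lambda^{s/100},\label{E2}\\
&\int_{t_n}^{t_{n+1}}\|R\|_{H^{-s}}\,dt\leq\Lambda^{-s/2}\Delta.\label{E3}
\end{align}
Here $R$ is the remainder of $\Psi$ in \eqref{A2}. By Corollary \ref{cor:M}, \eqref{E1} fails with probability $O((\ln\Lambda)^{-p})$ for every $p$. By the same corollary and Lemma \ref{lem:holder}, for each $n$, \eqref{E2} fails with probability $O(\Lambda^{-p})$. For \eqref{E3}, note that $|R|\leq K\Lambda^{-s}\sum|\Psi_{jk}|^{-1-s}$ and that $L^r\subset H^{-s}$ for $r=2/(1+2s)$. Since $r(1+s)<2$, Lemma \ref{lem:occ} shows that the moments of $\|R(t)\|_{H^{-s}}$ are $O(\Lambda^{-s})$. So \eqref{E3} also fails with probability $O(\Lambda^{-p})$. By a union bound, our event has probability $1-O((\ln\Lambda)^{-p})$. From now on we argue deterministically on it.

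If $\|h\|_{C^{1/3}}\leq H$ with $H\geq1$, and $e=\|h\|_{H^{-s}}\leq1$, then
\begin{equation}\label{interp}
\|h\|_{L^\infty}\leq CHe^{1/3},\qquad\|h\|_{L^2}\leq CHe^{5/6}.
\end{equation}
This follows by splitting $h$ smoothly at the frequencies $e^{-1}$ and $e^{-5/2}$ respectively. We prove by induction on $n$ that
\begin{equation}\label{induc}
\sup_t\|\Psi^{(n)}-\Psi^{(0)}\|_{H^{-s}}\leq2n\Delta\Lambda^{-s/4}.
\end{equation}
Assume \eqref{induc} for some $n$. By \eqref{E2} and \eqref{interp},
\begin{equation}\label{unif}
\|\Psi^{(n)}-\Psi^{(0)}\|_{L^\infty([0,T]\times\T)}\leq C\Lambda^{s/100-s/12}\leq\Lambda^{-s/15}.
\end{equation}
Let $W=\nabla F^\lambda(\Psi^{(n)}_{jk})-\nabla F^\lambda(\Psi^{(0)}_{jk})$. It is bounded by $C\lambda^3\Lambda^{-s/15}$ in $L^\infty$ and by $C\lambda^3\Lambda^{s/100}$ in $C^{1/3}(\T)$. Interpolating and using \eqref{trivial}, we get
\[
\|W\|_\M\leq C\Lambda^{s(3/200+1/200-1/30)}\leq1.
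\]
With \eqref{E1} and \eqref{E2}, this gives $\|\nabla F^\Lambda(\Psi^{(n)}_{jk})\|_\M\leq L+2$. So Lemma \ref{lem:lin} applies to the linearization around $\Psi^{(n)}$, with a constant at most $\exp(C\sqrt{\ln\Lambda})\leq\Lambda^{s/4}$.

The difference $h=\Psi^{(n+1)}-\Psi^{(n)}$ vanishes at $t=0$, and by \eqref{kernel}
\[
\mathcal Lh+\nabla\mathcal N^\Lambda(\Psi^{(n)})\,h=\mathbf 1_{[t_n,t_{n+1}]}R+O(\Lambda^3|h|^2).
\]
Let $e(t)=\sup_{[0,t]}\|h\|_{H^{-s}}$. We have $\||h|^2\|_{H^{-s}}\leq C\|h\|_{L^\infty}\|h\|_{L^2}$. As long as $e(t)\leq1$, Lemma \ref{lem:lin}, \eqref{E3} and \eqref{interp} therefore give
\[
e(t)\leq\Lambda^{-s/4}\Delta+C\Lambda^4e(t)^{7/6}.
\]
If $e(t)\leq2\Lambda^{-s/4}\Delta$, then $C\Lambda^4e(t)^{1/6}\leq C\Lambda^{-1}\leq1/4$, and so $e(t)\leq\frac43\Lambda^{-s/4}\Delta$. By continuity $e(T)\leq2\Lambda^{-s/4}\Delta$, which proves \eqref{induc} for $n+1$. For $n=\Lambda^{30}$, estimate \eqref{unif} is the proposition, with $c=s/15$.\qed

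\subsection{End of the proof of Theorem \ref{thm:flow}}
The map $\Psi(t)\mapsto\overline{\Psi(-t)}$ preserves all the equations and the measure $\gamma$. So it suffices to estimate positive times.

Let $x$ have law $\gamma$. For dyadic $\Lambda$, the process $\Theta^{2\Lambda}_tx$ is $\Lambda$-admissible. By Proposition \ref{prop:comp} and the Borel--Cantelli lemma, $\Theta^\Lambda_tx$ converges almost surely, locally uniformly in $(t,\sigma)$. We call the limit $\Phi_tx$. Summing the estimates of the proposition over the scales larger than $\Lambda$, we get for all $p$
\begin{equation}\label{rate}
\gamma\Big(\sup_{|t|\leq T}\|\Theta^\Lambda_tx-\Phi_tx\|_{L^\infty}>C\Lambda^{-c}\Big)\leq C_p(\ln\Lambda)^{-p}.
\end{equation}
Estimate \eqref{dom} passes to the limit, for open sets by Fatou's lemma and then for Borel sets by outer regularity:
\begin{equation}\label{dom2}
\gamma(\Phi_tx\in A)\leq C\gamma(A)^{1/8},\qquad|t|\leq T.
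\end{equation}
In particular $D(\Phi_tx)$ is almost surely locally integrable in time. Hence $F^\Lambda((\Theta^\Lambda_tx)_{jk})$ converges to $F((\Phi_tx)_{jk})$ almost everywhere in $(x,t,\sigma)$. By \eqref{dom} and Lemma \ref{lem:occ}, this sequence is bounded in $L^{3/2}(\gamma\otimes dt\otimes d\sigma)$ on bounded time intervals, so it converges in $L^1$. Thus $\Phi_tx$ is almost surely a solution. It is diffuse by \eqref{dom2}, and H\"older continuous by Lemma \ref{lem:holder}.

To prove i), apply Proposition \ref{prop:comp} to $\Phi^\eps_tx$, with $\Lambda$ the largest power of $2$ not exceeding $1/\eps$, and use \eqref{rate}.

The first statement in ii) follows from \eqref{dom2} and H\"older's inequality. For the second, a diffuse solution $\Psi$ is $\Lambda$-admissible for all $\Lambda$, so $\Theta^\Lambda_t\Psi(0)\to\Psi(t)$ in probability, locally uniformly in $t$. The law of $\Psi(0)$ is absolutely continuous with respect to $\gamma$, so the same sequence converges almost surely to $\Phi_t\Psi(0)$.

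Finally iii) is ii) applied to the diffuse solution $t\mapsto\Phi_{t+r}x$.\qed

\section{Proof of Theorem \ref{thm:gibbs}}\label{sec:gibbs}
The conservation of $\mathcal C$ and $\mathcal A$ follows from Lemma \ref{lem:reg} and uniform convergence. Let $f,f'\geq0$ be bounded continuous functions on $X$ with bounded supports. By Lemma \ref{lem:reg},
\[
\int f(\Theta^\Lambda_tx)f'(x)\,e^{-\beta U_{1/\Lambda}}\,dm=\int f(x)f'(\Theta^\Lambda_{-t}x)\,e^{-\beta U_{1/\Lambda}}\,dm.
\]
On bounded sets we have $m\leq C\gamma$, and $e^{-\beta U_{1/\Lambda}}\leq Ce^{CD}$ by \eqref{Ubound}. Also $U_{1/\Lambda}(x)\to U(x)$ whenever $D(x)<\infty$. By dominated convergence, the identity holds with $\Phi$ and $U$ in place of $\Theta^\Lambda$ and $U_{1/\Lambda}$. Letting $f'$ increase to $1$, we find $\int f\circ\Phi_t\,d\mu=\int f\,d\mu$. Since $\mu$ is finite on bounded sets, it is invariant.

If the circulations are positive, then $\mathcal A\geq2\pi\sum_j\Gamma_j|x_j^0|^2$. So the density of $\mu_{LM}$ with respect to $\gamma$ is at most $Ce^{-\beta U}$, which belongs to $L^2(\gamma)$ by Lemma \ref{lem:occ}. Hence $\mu_{LM}$ can be normalized. It is invariant because $\mu$, $\mathcal A$ and $\mathcal C$ are. A random solution with this law at all times is diffuse, and Theorem \ref{thm:flow} ii) applies to it.\qed

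\section{Proof of Theorem \ref{thm:coll}}\label{sec:coll}
Shrinking $J$ and reversing time if necessary, we may assume that $J$ is a compact subinterval of $(0,T)$. Write $\Psi(t)=\Phi_tx$. For a large ball $\mathcal B\subset X$ and dyadic $\lambda$, set
\[
I_\lambda(x)=\int_J\mathbf 1_{\mathcal B}(\Psi(t))\int_\T\nu_\lambda(\Psi_{jk})\,d\sigma\,dt.
\]
The measure $\mu$ is invariant under the flow and under translations in $\sigma$, so
\[
\int I_\lambda\,d\mu=2\pi|J|\int_{\mathcal B}\nu_\lambda(x_{jk}(0))\,e^{-\beta U}\,dm.
\]

We first bound this quantity from below. Use $y=x_{jk}(0)$ as a variable in place of $x_j^0$. Let $m_\lambda$ be the restriction of $\nu_\lambda(y)\,m$ to the set where $|y|\leq1$, $|x^0_l|\leq1$ for $l\neq j$, and $\|x-x^0\|_{L^\infty}$ is less than a fixed large constant. We choose $\mathcal B$ to contain this set. The mass of $m_\lambda$ lies between two positive constants. Moreover $\int D\,dm_\lambda\leq C$. Indeed, for the pair $\{j,k\}$, with $\mathfrak b$ the bridge of Lemma \ref{lem:occ}, we have $\E|y+\mathfrak b(\sigma)|^{-3/2}\leq C|\sigma|^{-3/4}$ for $|\sigma|\leq\pi$. Any other pair contains an index $l\notin\{j,k\}$, and we integrate first in $x^0_l$. By \eqref{Ubound} and Jensen's inequality, we conclude that $\int I_\lambda\,d\mu\geq c_1>0$ for all $\lambda$.

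Next we pass from $\mu$ to $\gamma$. If $I_\lambda(x)>0$, the trajectory visits $\mathcal B$, so that
\[
|x^0|\leq C+C\int_0^T D(\Psi(t))\,dt.
\]
The right-hand side has all exponential moments, by Jensen's inequality, \eqref{dom2} and Lemma \ref{lem:occ}. Therefore, on $\{I_\lambda>0\}$, the density $d\mu/d\gamma=Ce^{-\beta U+|x^0|}$ is bounded by a fixed function $w\in L^4(\gamma)$. Testing on constants, we also have $I_\lambda\leq2\pi[\nu_\lambda(\Psi_{jk})]_0$, which is bounded in $L^4(\gamma)$ by Proposition \ref{prop:key}. For $c_2=c_1/(2\|w\|_{L^1})$ we get
\[
c_1\leq\int I_\lambda w\,d\gamma\leq\frac{c_1}2+C\gamma(I_\lambda>c_2)^{1/2}.
\]
Together with Proposition \ref{prop:key} and Corollary \ref{cor:M}, this shows that for $L$ large the events
\[
\big\{I_\lambda>c_2,\quad[\nu_\lambda(\Psi_{jk})]_0+\|\nu_\lambda(\Psi_{jk})\|_\M\leq L\big\}
\]
have probability bounded from below. So with positive probability infinitely many of them occur.

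For such a datum, a subsequence of the measures $\nu_\lambda(\Psi_{jk})\,dt\,d\sigma$ converges weakly to a measure $\varrho$ on $[0,T]\times\T$ with $\varrho(J\times\T)\geq c_2$. Since $\Psi$ is continuous and $\nu_\lambda\to0$ uniformly away from the origin, $\varrho$ is supported in $\{\Psi_j=\Psi_k\}$. Testing the $\M$-norm on the constant $1$ and on a smooth function $\phi(t)$, we obtain
\[
\Big|\int\phi(t)\,d\varrho\Big|\leq CL\|\phi\|_{H^b}.
\]
As $b<1/2$, a bump function of height one has arbitrarily small $H^b$ norm when it is narrow enough. So the time marginal of $\varrho$ has no atoms in $J$. It gives positive mass to the set of collision times in $J$, which is therefore uncountable.\qed

\end{document}
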